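\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,bbm,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbbm{C}}
\newcommand{\Z}{\mathbbm{Z}}
\newcommand{\E}{\mathbbm{E}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\rms}[1]{\|#1\|_{\E}}
\DeclareMathOperator{\Ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}

\title{How many $T$ gates does an arbitrary unitary need?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every unitary on $n$ qubits can be approximated by Clifford gates and $T$ gates. At constant error, the number of $T$ gates needed in the worst case was known to lie between $\Omega(2^n)$ and $\widetilde O(2^{8n/7})$. The lower bound holds even for adaptive circuits, in which gates may depend on the outcomes of earlier measurements. We show that it is tight in this model: every unitary can be implemented to diamond-norm error $\varepsilon$ by an adaptive circuit that uses $O(2^n\log^{16}(2/\varepsilon))$ $T$ gates in every run. The optimal $T$-count at small constant error is therefore $\Theta(2^n)$. The proof rests on a feedback construction whose free phases are selected by a measurement that reveals almost nothing about the input. The upper bound is extended to multiplexed unitaries, isometries and channels. The question remains open for circuits without measurements.
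\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Compiling a given unitary into a fixed set of gates is one of the basic tasks of quantum computation. In fault-tolerant architectures, the usual choice consists of the Clifford gates and $T=\operatorname{diag}(1,e^{i\pi/4})$. Clifford gates and measurements are comparatively cheap there, whereas each $T$ gate consumes a distilled magic state \cite{BK05}. This makes the number of $T$ gates, the \emph{$T$-count}, a standard measure of cost.

We work in the model of Gosset, Kothari and Wu \cite{GKW24}. An \emph{adaptive circuit} consists of Clifford gates, $T$ gates and computational-basis measurements, acting on the input and on ancillas prepared in $\ket0$. Each operation may depend in an arbitrary way on the earlier outcomes. Ancillas, Clifford gates and classical computation are not counted. Let $\cT(n,\varepsilon)$ be the least $t$ such that every $U\in U(2^n)$ can be implemented to diamond-norm error $\varepsilon$ by an adaptive circuit that never uses more than $t$ $T$ gates. For small $\varepsilon$, it was shown in \cite[Thm.~4.3]{GKW24} that
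\begin{equation}\label{eq:lower}
 \cT(n,\varepsilon)=\Omega\Big(2^n\sqrt{\log(1/\varepsilon)}+\log(1/\varepsilon)\Big),
\end{equation}
even if only the expected number of $T$ gates is counted. That paper leaves the optimal $T$-count of general unitaries as an open problem, and Tan \cite{Tan25} conjectured that \Cref{eq:lower} is tight for constant $\varepsilon$. Here we prove that it is.\vspace*{5pt}

\paragraph{\bf Related work} For states and for diagonal unitaries, the optimal $T$-count at constant error is $\Theta(2^{n/2})$ \cite{GKW24}. Writing a general unitary as a product of $2^n$ Householder reflections, each of which costs two state preparations, gives $\widetilde O(2^{3n/2})$ \cite{Kli13,LKS24}, where $\widetilde O$ hides factors polynomial in $n$. The exponent $3/2$ was lowered to $4/3$ by Tan \cite{Tan25}, to $5/4$ by Yuan, Zhang and Zi \cite{YZZ26}, and to $8/7$ by Liu et al.\ \cite{LZJ26}. The last paper also shows that $8/7$ is optimal within a restricted model that contains its construction. Bounds that depend on the target can be found in \cite{FHW26,Sun26}. None of these worst-case constructions needs measurements, but to our knowledge no smaller exponent was known for adaptive circuits either.

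Our argument has a parallel in one recent paper and builds on a second. Garbaravi\v{c}ius and Wolf \cite{GW26} study the number of switches between two Hamiltonians that are needed to reach every unitary. They lower the rank of $W-\1$ by one Householder reflection at a time, in the spirit of \cite{IKV06}, and observe that each reflection can be selected from a large family so as to be cheap. \Cref{lem:rank} can be read as a rank reduction of this kind, but it lowers the rank by a large factor in one step, and we leave the selection to a measurement.

The second paper is OpenAI's solution of the constant-error unitary synthesis problem for Boolean oracles \cite{Ope26}. We take three things from it: the smaller unitary $F$ obtained by feeding coordinates back through diagonal phases, the identity by which $F$ intertwines a forward and a backward geometric series (both in \Cref{lem:rank}), and the method of implementing such series by recording the visited indices and erasing the last one with amplitude amplification (\Cref{lem:circuit}). In \cite{Ope26} the phases stay in superposition. The oracle then has to store $F$ for all their values, and its truth table has size $2^{\mathrm{poly}(n)}$. For this reason that construction does not improve the known $T$-counts.\vspace*{5pt}

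\paragraph{\bf Overview of results} Our main result (\Cref{thm:main} and \Cref{cor:main}) is
\begin{equation}\label{eq:upper}
 \cT(n,\varepsilon)=O\big(2^n\log^{16}(2/\varepsilon)\big).
\end{equation}
Together with \Cref{eq:lower}, this determines $\cT(n,\varepsilon)$ up to a constant factor for every small fixed $\varepsilon$, and up to a factor polynomial in $n$ whenever $\log(1/\varepsilon)$ is polynomial in $n$.

The first new step is to \emph{measure} the phases. Afterwards, only the few matrices $F$ that belong to the observed outcome have to be compiled, and they have far fewer entries in total than $U$. The price is that the encoding produced by the geometric series cannot be undone in the way it is in \cite{Ope26}. What we obtain is a controlled-$U$ followed by a random, but known, isometry into a larger space (\Cref{prop:sync}).

This weaker operation is enough to move one qubit of $U\psi$ into a separate register. The second new step is a measurement that shrinks the enlarged space again without disturbing the state (\Cref{lem:balance}). Alternating the two steps (\Cref{prop:round}) leads to a recursion whose cost decreases geometrically.

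In \Cref{sec:iso} we deduce bounds for isometries and channels, and list what our method does not settle.

\section{Preliminaries}\label{sec:prelim}

All registers consist of qubits, so their dimensions are powers of two. Logarithms are to base two, and the constants in $O(\cdot)$ are absolute. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Frobenius norm. A \emph{multiplexor} with $K$ blocks of dimension $d\geq2$ is a unitary
\[
 \sum_{c=1}^K\proj c\otimes U_c,\qquad U_c\in U(d),
\]
and its \emph{size} is $\sigma:=\sqrt K\,d$. So $\sigma^2$ is the total number of entries of the blocks.

We allow circuits to draw classical random numbers, for instance Haar-random matrices.\footnote{Matrices that we select as functions of these numbers can be selected measurably. The target of a subroutine can first be rounded to a finite net, at an arbitrarily small additional error.} This does not change the model. Indeed, the resulting channel is an average of channels of circuits without random numbers and with no larger $T$-count. In finite dimensions, such an average is a finite convex combination. Its weights can be sampled to any precision by measuring qubits in the state $(\ket0+\ket1)/\sqrt2$.

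The \emph{record} $x$ of a run consists of its random numbers and its measurement outcomes. Measured qubits are reset to $\ket0$. Let $L_x$ be the product of the gates and projections of the run, multiplied by $\sqrt2$ for each measured qubit. Throughout, $\E$ is the expectation with respect to the \emph{reference distribution} of $x$, in which every measurement outcome is a fair coin. Then $\E L_x^*L_x=\1$, and the circuit implements the channel $\rho\mapsto\E L_x\rho L_x^*$. For an operator $A=A_x$ that depends on the record, define
\[
 \rms{A}:=\big\|\E A_x^*A_x\big\|^{1/2}.
\]
This is the operator norm of $\psi\mapsto(A_x\psi)_x$ as a map into the square-integrable functions of $x$. We say that a circuit \emph{realizes} a family of isometries $V=V_x$ with error $\delta$ if $\rms{L-V}\leq\delta$. Here $L$ is restricted to inputs with all ancillas in $\ket0$, and $V$ is understood to leave all qubits outside its output registers in $\ket0$. Since $V_x$ is determined by the record, the rest of the circuit may depend on it. We will use three simple properties:
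\begin{enumerate}[(a)]
\item Errors add under concatenation, also if the second circuit depends on the record of the first. This follows from $L'L-V'V=L'(L-V)+(L'-V')V$ by conditioning on the first record.
\item The norm of $\sum_c\proj c\otimes A_c$ is $\max_c\rms{A_c}$.
\item If $V_x=V$ does not depend on $x$, the implemented channel is within diamond distance $2\delta$ of $\rho\mapsto V\rho V^*$, because the two channels have Stinespring isometries at distance at most $\delta$.
\end{enumerate}
By (a), we may analyze a circuit as if its subroutines were exact, and add their errors at the end.

A Boolean function that can be computed with $t$ AND gates and any number of XOR and NOT gates can be added into a register exactly with $O(t)$ Toffoli gates, and thus with $O(t)$ $T$ gates. Beyond this, we rely on two results from \cite[Thms.~1.2 and~1.4]{GKW24}. Without measurements and with error $2^{-\ell}$, a diagonal unitary on $\C^D$ costs $O(\sqrt{D\ell}+\ell)$ $T$ gates, and $m$ parallel copies of a single-qubit gate cost $O(m+\ell)$. By the Euler decomposition, the first bound also holds for a multiplexor with $D$ blocks of dimension two. The following consequences are routine.

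\begin{lemma}\label{lem:tools}
For $\ell\geq1$, the following can be realized with error $2^{-\ell}$ and the stated number of $T$ gates. Only (iv) uses measurements.
\begin{enumerate}[(i)]
\item Any multiplexor of size $\sigma$ with blocks of dimension $d$: $O\big(\sigma\sqrt d\,(\ell+\log d)\big)$.
\item For any unit vectors $v_1,\ldots,v_K\in\C^d$, a unitary with $\ket c\ket0\mapsto\ket c\otimes v_c$, as well as its inverse: $O(\ell\sqrt{Kd})$.
\item The Fourier transform over $\Z_q$ on each of $d$ registers: $O\big((d+\ell+\log q)\log^2q\big)$.
\item A multiplexor of size $\sigma$ whose blocks are independent and Haar-distributed under the reference distribution: $O(\ell\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(i)} The recursive cosine-sine decomposition (see \cite{Tan25}) gives a product of $d-1$ multiplexors, each with $Kd/2$ blocks of dimension two. Implement each with error $2^{-\ell}/d$.

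\emph{(ii)} Prepare $v_c$ one qubit at a time, controlled on $c$ and on the previous qubits. The $i$-th step from the end is a multiplexor with $Kd2^{-i}$ blocks of dimension two. With error $2^{-\ell-i}$ it costs $O\big((\ell+i)\sqrt{Kd2^{-i}}\big)$, which is summable over $i$. Reversing the circuit gives the inverse.

\emph{(iii)} The usual circuit consists of Clifford gates and $O(\log^2q)$ controlled phase gates. To apply one of the latter to all $d$ registers, compute the AND of its two qubits in each register, apply $d$ copies of a single-qubit phase gate, and uncompute.

\emph{(iv)} Draw independent Haar unitaries $V_c$ and use (ii) to map $\ket c\ket j\ket0\mapsto\ket c\ket j\otimes V_c\ket j$. Apply Hadamard gates to the register holding $j$ and measure it. This realizes the blocks $V_cD$, where $D$ is a diagonal matrix of signs determined by the outcome.
\end{proof}

We now turn to the rank reduction. Split the computational basis of $\C^d$ into two parts, spanning subspaces $X$ and $Y$ with orthogonal projections $P$ and $Q$. For a unitary $G$ such that $\1-GQ$ is invertible, set
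\[
 \Phi(G):=P(\1-GQ)^{-1}:\ \C^d\to X.
\]

\begin{lemma}\label{lem:rank}
Let $U\in U(d)$ and let $Z$ be a diagonal unitary such that $\Phi(UZ)$ and $\Phi(U^*Z^*)$ are defined. Then $F:=\Phi(UZ)U|_X$ is a unitary on $X$, and
\begin{equation}\label{eq:intertwine}
 \Phi(UZ)\,U=F\,\Phi(U^*Z^*).
\end{equation}
Moreover, with $W:=U(P+ZQ)$, we have $F\oplus\1_Y=RW$ for a unitary $R$ that satisfies $\Ran(R-\1)\subseteq(W-\1)Y$.
\end{lemma}
\emph{Remark: }If $Y$ is spanned by one vector $y$, then $R$ is the Householder reflection along $(W-\1)y$ from \cite[Lemma~2]{GW26}. In general, $R$ is a product of at most $\dim Y$ such reflections, which bring the rank of $W-\1$ down to at most $\dim X$. The phases in $Z$ are free parameters of this reduction. The first two claims are \cite[Sec.~4]{Ope26} in different notation.
\begin{proof}
For $v\in X$, the vector $w:=(\1-UZQ)^{-1}Uv$ satisfies $w=U(v+ZQw)$. Hence $\|w\|^2=\|v\|^2+\|Qw\|^2$, so $Fv=Pw$ has the same norm as $v$. Next, $Z$ commutes with $Q$, so that $U-Z^*Q=UP-(\1-UZQ)Z^*Q$. As $PZ^*Q=0$, we get
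\[
 \Phi(UZ)\,U\,(\1-U^*Z^*Q)=\Phi(UZ)\,UP-PZ^*Q=FP,
\]
which is \Cref{eq:intertwine}. Finally, $w=Wv+WQw$ gives $Fv-Wv=(W-\1)Qw$. So $(F\oplus\1_Y)-W$ maps both $X$ and $Y$ into $(W-\1)Y$.
\end{proof}

\section{Controlled unitaries up to a known isometry}\label{sec:sync}

In this section, $\mu\geq2$ and $S\geq\mu$ are powers of two, $d\geq2S^2$, and $X\subseteq\C^d$ is spanned by the basis vectors whose first $\log\mu$ bits vanish. So $\dim X=d/\mu$. The series $\Phi(G)=\sum_{t\geq0}P(GQ)^t$ describes a state that is rotated by $G$ again and again, and that loses its component in $X$ before each rotation. We first show that a random $G$ loses a fraction of order $1/\mu$ per step.

\begin{lemma}\label{lem:decay}
If $G\in U(d)$ is Haar-distributed, then $\E\|(GQ)^S\|_2^2\leq2d\,e^{-S/(2\mu)}$.
\end{lemma}
\begin{proof}
With $k:=S-1$ we have $\|(GQ)^S\|_2=\|(QGQ)^k\|_2$. We compare $G$ with a matrix $\Gamma$ of independent standard complex Gaussians. Each entry of $(QGQ)^k$ can be written as $f(G)=\tr(AG^{\otimes k})$, where $A$ commutes with all permutations $\pi$ of the $k$ tensor factors. Let $\cyc(\pi)$ be the number of cycles of $\pi$, and set $\Omega:=\sum_\pi d^{\cyc(\pi)}\pi$. The Weingarten formula \cite{CS06}, whose coefficients are those of $\Omega^{-1}$ in the group algebra, and Wick's formula give
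\[
 \E|f(G)|^2=k!\,\tr(AA^*\Omega^{-1}),\qquad \E|f(\Gamma)|^2=k!\,\tr(AA^*).
\]
The operator $\Omega$ is Hermitian. Since $\sum_\pi d^{\cyc(\pi)}=d(d+1)\cdots(d+k-1)\leq d^ke^{1/4}$, it satisfies $\|\Omega-d^k\1\|\leq d^k/2$. Therefore $\E|f(G)|^2\leq2d^{-k}\,\E|f(\Gamma)|^2$.

Let $p:=\dim Y$. By Wick's formula, $\E\|(Q\Gamma Q)^k\|_2^2$ counts the pairs of paths $(i_0,\ldots,i_k)$ and $(j_0,\ldots,j_k)$ in $\{1,\ldots,p\}$ with the same endpoints, together with a permutation $\pi$ of $\{1,\ldots,k\}$ such that $(j_{t-1},j_t)=(i_{\pi(t)-1},i_{\pi(t)})$ for all $t$. Setting $\pi(0):=0$, we have $j_t=i_{\pi(t)}$. The remaining conditions say that $t\mapsto i_t$ is constant on the cycles of the permutation $\pi'$ of $\{0,\ldots,k\}$ defined by
\[
 \pi'\big(\pi(t-1)\big):=\pi(t)-1\quad(1\leq t\leq k),\qquad\pi'\big(\pi(k)\big):=k.
\]
Since $\pi'$ determines $\pi$, the count is at most $\sum_{\pi'}p^{\cyc(\pi')}=p(p+1)\cdots(p+k)$, where the sum runs over all permutations of $k+1$ elements. Altogether,
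\[
 \E\|(GQ)^S\|_2^2\leq2d\Big(\frac{p+k}{d}\Big)^S\leq2d\Big(1-\frac1{2\mu}\Big)^S,
\]
where we used $p=d-d/\mu$ and $k\leq d/(2S)\leq d/(2\mu)$.
\end{proof}

Stopping the process after $S$ steps and recording the time of loss in a clock register gives
\begin{equation}\label{eq:J}
 J(G):=\sum_{t=0}^{S-1}\ket t\otimes P(GQ)^t+\ket S\otimes(GQ)^S:\quad\C^d\to\C^{2S}\otimes\C^d .
\end{equation}
This is an isometry because $\|v\|^2=\|Pv\|^2+\|GQv\|^2$. Although we cannot yet afford to apply a given $U$, we can afford $J(UZ)$ if we accept random phases $Z$.

\begin{lemma}\label{lem:circuit}
Let $U_1,\ldots,U_K\in U(d)$ and $\sigma=\sqrt K\,d$. With error $2^{-\ell}$ and $O\big(S^{3/2}(\ell+\log S)\sigma\big)$ $T$ gates, one can realize
\[
 \sum_c\proj c\otimes\Big(\proj0\otimes J(U_cZ)+\proj1\otimes J(U_c^*Z^*)\Big).
\]
Here $Z$ is a diagonal unitary that is determined by the measurement outcomes alone.
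\end{lemma}
\begin{proof}
Let $e\in\{0,1\}$ be the value of the second register, and set $U_{c,0}:=U_c$, $U_{c,1}:=U_c^*$ and $q:=2S$. Add a clock register and $d$ counters $\nu_1,\ldots,\nu_d\in\Z_q$, all initialized to zero. With $N_j$ the unitary that increments $\nu_j$, define the unitary
\[
 B:=\sum_{c,e,j}\proj{c,e}\otimes U_{c,e}\proj j\otimes N_j .
\]
For $t=0,\ldots,S-1$, first exchange the clock values $t$ and $t+1$ if the data register is in $Y$, and then apply $B$ if the clock shows $t+1$. This produces \Cref{eq:J} with $B$ in place of $G$. Finally, negate all counters if $e=1$, apply the Fourier transform to each of them, and measure them. The outcomes can be read as $q$-th roots of unity $z_1,\ldots,z_d$, and their effect is to replace $N_j$ by $z_j$ if $e=0$, and by $\bar z_j$ if $e=1$. We thus obtain the claimed isometry with $Z=\operatorname{diag}(z_1,\ldots,z_d)$.

It remains to implement $B^h$, where $h$ is a control qubit. We only need it on states with $\sum_j\nu_j<S$, where the counters are regarded as integers in $\{0,\ldots,q-1\}$. Add a second register of dimension $d$ and a register of dimension $q$, both in $\ket0$. Let $\cA$ be the unitary that does the following if $h=1$ and the data register holds $j$:
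\begin{enumerate}[1.]
\item Prepare $U_{c,e}\ket j$ in the second register.
\item Increment $\nu_j$.
\item Write into the $q$-dimensional register the position $\rho$ of $j$ in the ordered list of indices with non-zero counters. This list contains $j$ and has at most $S$ elements.
\item Compute $j$ from $\rho$ and the counters, and use it to clear the data register. Then swap the two registers of dimension $d$.
\end{enumerate}
At the end, and for both values of $h$, $\cA$ applies Hadamard gates to the $q$-dimensional register. Let $\Pi'$ project onto the states in which both added registers are zero, and let $\Pi\leq\Pi'$ impose $\sum_j\nu_j<S$ in addition. Since every $\rho$ is mapped to $0$ with amplitude $q^{-1/2}$, we have $\Pi'\cA\Pi=q^{-1/2}B^h\Pi$.

Now we use amplitude amplification \cite{BHMT02} in its oblivious form \cite{BCC14}. Choose $m=O(\sqrt q)$ such that $\theta:=\pi/(4m+2)$ has $\sin\theta\leq q^{-1/2}$. By including in $\cA$ a rotation of one more qubit, which $\Pi$ and $\Pi'$ require to be zero, we get $\Pi'\cA\Pi=\sin(\theta)B^h\Pi$. For $v\in\Ran\Pi$, this implies $\Pi'\cA v=\sin(\theta)B^hv$ and $\cA\Pi\cA^*B^hv=\sin(\theta)\cA v$. Hence $\cA(2\Pi-\1)\cA^*(\1-2\Pi')$ rotates the plane spanned by $\cA v$ and $B^hv$ by the angle $2\theta$, and $m$ such rotations turn $\cA v$ into $B^hv$.

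In total, $\cA$, $\cA^*$ and the reflections are used $O(S^{3/2})$ times. At the required precision, step~1 and the single-qubit rotation cost $O((\ell+\log S)\sigma)$ by \Cref{lem:tools}(ii). Steps~2--4, the reflections, the clock updates and the final negation need $O(d\log q)$ Toffoli gates each. Indeed, $j$ can be converted to unary with $O(d)$ AND gates and back with XOR gates, and the remaining computations are passes over the $d$ counters with $O(\log q)$ AND gates per counter. The cost of the Fourier transforms is within the stated bound by \Cref{lem:tools}(iii).
\end{proof}

By \Cref{eq:intertwine}, the two branches in \Cref{lem:circuit} differ essentially by $U_c$ on the input side and by a few small unitaries on the output side. This leads to the following.

\begin{proposition}\label{prop:sync}
Let $\ell$ be a power of two, $g:=4\ell$ and $S=g\mu$. For any $U_1,\ldots,U_K\in U(d)$ and $\sigma=\sqrt K\,d$, one can realize
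\begin{equation}\label{eq:sync}
 \sum_c\proj c\otimes\Big(\proj0\otimes W_c+\proj1\otimes W_cU_c\Big)
\end{equation}
with error $O(2^{-\ell})$, where the $W_c:\C^d\to\C^{gd}$ are isometries that depend on the record. The circuit uses $O\big(S^{3/2}(\ell+\log S)\sigma\big)$ $T$ gates and, in addition, one subroutine that realizes a multiplexor of size $\sigma\sqrt{2g/\mu}$ with error $2^{-\ell}$.
\end{proposition}
\begin{proof}
Denote the value of the control qubit by $e$. The circuit has four steps.
\begin{enumerate}[1.]
\item Apply $\sum_e\proj e\otimes R_e$ with independent Haar unitaries $R_0,R_1\in U(d)$, using \Cref{lem:tools}(iv). Set $V_c:=R_0U_cR_1^*$.
\item Apply \Cref{lem:circuit} to the unitaries $V_c$.
\item On the lowest $\log S$ qubits of the clock, apply $\ket t\mapsto S^{-1/2}\sum_\zeta\zeta^{t}\ket\zeta$, where $\zeta$ runs over the $S$-th roots of unity. If $e=1$, replace $\zeta$ by $\bar\zeta$ afterwards.
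\item If $e=1$, apply $F_{c,\zeta}:=\Phi(\zeta V_cZ)V_c|_X$ to the last $\log(d/\mu)$ data qubits.
\end{enumerate}
Step~4 is a multiplexor with $2KS$ blocks of dimension $d/\mu$, so it has the stated size. The output register is $\C^S\otimes X\simeq\C^{gd}$. The highest clock qubit and the first $\log\mu$ data qubits count as ancillas. They are non-zero only in the last term of \Cref{eq:J}.

To bound the error, we treat the four steps as exact, fix $c$, and drop it from the notation. Under the reference distribution, $Z$ is independent of $(R_0,R_1)$. Consequently, $G_0:=VZ$ and $G_1:=V^*Z^*$ are Haar-distributed, and the pair $(V,Z)$ is independent of $R_0$ and, separately, of $R_1$. For any operator $\Delta$ on $\C^d$ that is a function of $(V,Z)$, averaging over $R_e$ therefore gives
\begin{equation}\label{eq:twirl}
 \rms{\Delta R_e}=|\Delta|,\qquad\text{where}\quad|\Delta|:=\big(\E\|\Delta\|_2^2/d\big)^{1/2}.
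\end{equation}
By \Cref{lem:decay}, the remainders $D_e:=(G_eQ)^S$ satisfy $|D_e|\leq\eta:=\sqrt2\,e^{-\ell}$.

A Haar unitary $G$ almost surely has no eigenvector in $Y$, and then $GQ$ has spectral radius less than one. So the hypotheses of \Cref{lem:rank} hold almost surely, and $\Phi(G)=\sum_tP(GQ)^t$ converges. The distribution of $G$ does not change if it is multiplied by a uniformly random phase. Averaging over this phase removes the cross terms, so that
\begin{equation}\label{eq:tail}
 \E\Big\|\sum_{t\geq S}P(GQ)^t\Big\|_2^2=\sum_{t\geq S}\E\big\|P(GQ)^t\big\|_2^2\leq\E\big\|(GQ)^S\big\|_2^2\leq d\eta^2 .
\end{equation}
The first inequality follows by telescoping $\|Pv\|^2=\|v\|^2-\|GQv\|^2$.

With $\zeta_0:=\zeta$ and $\zeta_1:=\bar\zeta$, define
\[
 J_e:=\frac1{\sqrt S}\sum_\zeta\ket\zeta\otimes\sum_{t<S}P(\zeta_eG_eQ)^t,\qquad
 \Phi_e:=\frac1{\sqrt S}\sum_\zeta\ket\zeta\otimes\Phi(\zeta_eG_e),
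\]
and $\widehat F:=\sum_\zeta\proj\zeta\otimes F_\zeta$. Then \Cref{eq:tail} gives $|J_e-\Phi_e|\leq\eta$, and \Cref{lem:rank}, applied with $\zeta Z$ in place of $Z$, gives $\Phi_0V=\widehat F\Phi_1$. Furthermore, $J_0^*J_0=\1-D_0^*D_0$. Hence there is a polar decomposition $J_0=\widetilde W(\1-D_0^*D_0)^{1/2}$ with an isometry $\widetilde W:\C^d\to\C^{gd}$, and $(1-\sqrt{1-s})^2\leq s$ for $s\in[0,1]$ shows $|J_0-\widetilde W|\leq\eta$. We set $W:=\widetilde WR_0$.

Apart from the last term of \Cref{eq:J}, which contributes at most $|D_e|\leq\eta$ to the error, the circuit applies $J_0R_0$ if $e=0$ and $\widehat FJ_1R_1$ if $e=1$. The targets are $W=\widetilde WR_0$ and $WU=\widetilde WVR_1$, respectively. Since
\[
 \widehat FJ_1-\widetilde WV=\widehat F(J_1-\Phi_1)+(\Phi_0-J_0)V+(J_0-\widetilde W)V,
\]
\Cref{eq:twirl} bounds the errors of the two branches by $2\eta$ and $4\eta$. These bounds hold for every $c$, so property (b) completes the proof.
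\end{proof}

It matters that both branches in \Cref{eq:sync} carry the same $W_c$, because this allows them to interfere:

\begin{corollary}\label{cor:split}
Let $0\leq A_c\leq\1$ be operators on $\C^d$. With the assumptions, error and cost of \Cref{prop:sync}, one can realize
\[
 \sum_c\proj c\otimes\Big(\ket0\otimes W_{c,0}\sqrt{A_c}+\ket1\otimes W_{c,1}\sqrt{\1-A_c}\Big),
\]
where the $W_{c,y}:\C^d\to\C^{gd}$ are isometries that depend on the record.
\end{corollary}
\begin{proof}
Let $\Theta_c:=\arccos\sqrt{A_c}$ and $U_c:=e^{2i\Theta_c}$. Start with the control qubit in $\ket0$, and apply a Hadamard gate to it before and after \Cref{eq:sync}. The two components of the result are $W_c(\1+U_c)/2=W_ce^{i\Theta_c}\cos\Theta_c$ and $W_c(\1-U_c)/2=-iW_ce^{i\Theta_c}\sin\Theta_c$.
\end{proof}

\section{Extracting the output qubit by qubit}\label{sec:main}

Each use of \Cref{cor:split} enlarges the data register by a factor $g$, and we have to win this factor back. Suppose that the state lies in an $r$-dimensional subspace of a much larger space. After a random rotation, we could cut that space into $M$ parts and measure which part the state is in. This would disturb the state by an amount that is only polynomially small in the ratio of the dimensions. The next lemma removes the disturbance by letting neighboring parts share their weight.

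\begin{lemma}\label{lem:balance}
There is a constant $C_0\geq1$ with the following property. Let $a\geq C_0M^2r$, and let $V=\sum_{s=1}^M\ket s\otimes V_s$ be a Haar-random isometry from $\C^r$ to $\C^M\otimes\C^{a/M}$. With probability at least $1-2Me^{-r}$, there are operators $0\leq A_s\leq\1$ on $\C^{a/M}$ such that, with indices modulo $M$,
\begin{equation}\label{eq:balance}
 \forall s:\quad V_s^*A_sV_s+V_{s+1}^*(\1-A_{s+1})V_{s+1}=\frac{\1}{M}.
\end{equation}
\end{lemma}
\begin{proof}
Set $B_s:=\sum_{t\leq s}V_t^*V_t$ for $s=0,\ldots,M$, so that $B_0=0$ and $B_M=\1$. For a fixed unit vector $v$, the vector $Vv$ is uniformly distributed on the sphere, and $\langle v,B_sv\rangle$ is a $2$-Lipschitz function of it with mean $s/M$. By concentration on the sphere \cite[Thm.~5.1.4]{Ver18}, it deviates from its mean by more than $1/(4M)$ with probability at most $2e^{-c_0a/M^2}$, where $c_0>0$ is a constant. The unit sphere of $\C^r$ has a $\frac14$-net with at most $81^r$ points, and the norm of a Hermitian operator is at most twice the largest modulus of its quadratic form on this net \cite[Ch.~4]{Ver18}. If $c_0C_0\geq1+\ln81$, a union bound therefore shows that, with the claimed probability,
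\[
 \forall s:\quad\Big\|B_s-\frac sM\1\Big\|\leq\frac1{2M}.
\]
In this case, for $s=1,\ldots,M$, the operators
\[
 H_s:=B_s-\frac{2s-1}{2M}\1\qquad\text{and}\qquad H_s':=\frac{2s-1}{2M}\1-B_{s-1}
\]
are positive semidefinite and add up to $V_s^*V_s$. With $V_s^+$ the pseudoinverse, the operator $A_s:=(V_s^+)^*H_sV_s^+$ thus satisfies $0\leq A_s\leq\1$, $V_s^*A_sV_s=H_s$ and $V_s^*(\1-A_s)V_s=H_s'$. Now \Cref{eq:balance} follows from $H_s+H_{s+1}'=\1/M$ for $s<M$, and from $H_M=H_1'=\1/(2M)$.
\end{proof}

From here on, $C_0$ and $\ell$ are powers of two, and we fix
\begin{equation}\label{eq:param}
 g:=4\ell,\qquad M:=4g^2,\qquad\kappa:=C_0M^2,\qquad S:=2^{41}\kappa^2,\qquad\mu:=S/g .
\end{equation}
In particular, $\kappa=O(\ell^4)$ and $S=O(\ell^8)$. The next statement takes a state that is encoded with redundancy $\kappa$, moves its first qubit into the label register, and leaves the other qubits encoded with the same redundancy.

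\begin{proposition}\label{prop:round}
Let $r\geq2S^2$, and let $W_1,\ldots,W_K:\C^r\to\C^{\kappa r}$ be isometries. There is a circuit which, when applied after $\sum_c\proj c\otimes W_c$, realizes
\[
 \sum_c\sum_{y\in\{0,1\}}\ket{c,y}\bra c\otimes W'_{c,y}\big(\bra y\otimes\1\big)
\]
with error $O(2^{-\ell})$. Here the $W'_{c,y}:\C^{r/2}\to\C^{\kappa r/2}$ are isometries that depend on the record. The circuit uses \Cref{cor:split} twice, both times with size $\sqrt K\kappa r/(2g)$, and $O(\ell\kappa r)$ further $T$ gates.
\end{proposition}
\begin{proof}
Let $a:=\kappa r$. In the first part of the circuit, we shrink the data register. Apply a Haar-random $R\in U(a)$ using \Cref{lem:tools}(iv). For each $c$, the isometry $RW_c=\sum_s\ket s\otimes V_{c,s}$ is then Haar-random. Call $c$ \emph{good} if \Cref{eq:balance} has a solution $(A_{c,s})_s$, and set $A_{c,s}:=0$ otherwise. Apply \Cref{cor:split} to these operators, with $(c,s)$ as the label. The dimension is $a/M\geq2S^2$, and the size is $\sqrt{KM}\,a/M=\sqrt K\,a/(2g)$. Subtract the new qubit from $s$ modulo $M$, and measure $s$. For the outcome $s$, the operator that has been applied to $\C^r$ in branch $c$ is
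\[
 L_c=\sqrt M\Big(\ket0\otimes W_{c,s,0}\sqrt{A_{c,s}}\,V_{c,s}+\ket1\otimes W_{c,s+1,1}\sqrt{\1-A_{c,s+1}}\,V_{c,s+1}\Big).
\]
It maps into a space of dimension $2ga/M=a/(2g)\geq r$.

If $c$ is good, \Cref{eq:balance} says that $L_c$ is an isometry, and we set $\widetilde W_c:=L_c$. Otherwise, let $\widetilde W_c$ be any isometry between the same spaces. Whether $c$ is good depends only on $R$, and $L_c^*L_c$ averages to $\1$ for every fixed $R$. So \Cref{lem:balance} and $r\geq2S^2$ give
\[
 \rms{L_c-\widetilde W_c}\leq2\sqrt{2Me^{-r}}=O(2^{-\ell}).
\]
By property (b), no union bound over $c$ is needed.

In the second part, apply \Cref{cor:split} to the projections $\widetilde W_c(\proj0\otimes\1)\widetilde W_c^*$. The dimension is now $a/(2g)$, so the size is again $\sqrt K\,a/(2g)$, and the output register has dimension $a/2$. If $W_{c,y}$ are the resulting isometries, then $\widetilde W_c\sum_y\ket y\otimes\varphi_y$ is mapped to $\sum_y\ket y\otimes W_{c,y}\widetilde W_c(\ket y\otimes\varphi_y)$. This is the claim, with $W'_{c,y}:=W_{c,y}\widetilde W_c(\ket y\otimes\1)$.
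\end{proof}

We can now close the recursion.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for every $\varepsilon\in(0,1)$, every multiplexor of size $\sigma$ can be realized with error $\varepsilon$ by an adaptive circuit that uses at most
\[
 C\,\sigma\log^{16}(2/\varepsilon)
\]
$T$ gates in every run.
\end{theorem}
\emph{Remark: }We have made no attempt to optimize $C$ or the exponent $16$.
\begin{proof}
We first show that there are constants $C_1$ and $\ell_0$ such that the following holds for every power of two $\ell\geq\ell_0$:
\begin{itemize}
\item[$(*)$] A multiplexor of size $\sigma$ can be realized with error $2^{-\ell/2}$ by $C_1\sigma\ell^{16}$ $T$ gates and by subroutines that realize, with error $2^{-\ell}$ each, multiplexors whose sizes add up to at most $2^{-17}\sigma$.
\end{itemize}
Let the blocks be $U_1,\ldots,U_K\in U(d)$. Use the parameters in \Cref{eq:param} and define $k$ by $2^k=2^{36}\kappa^2$. If $d<2^{k+1}S^2=O(\ell^{24})$, then \Cref{lem:tools}(i) gives a circuit with $O(\sigma\ell^{13})$ $T$ gates and no subroutines. So assume $d\geq2^{k+1}S^2$.

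Append $\log\kappa$ ancillas to the input, and define the isometries $W_c\varphi:=U_c^*\varphi\otimes\ket0$. An input $\psi$ in branch $c$ then equals $W_cU_c\psi$. In other words, it is already an encoding of the desired output. Apply \Cref{prop:round} $k$ times. In round $i=0,\ldots,k-1$, there are $2^iK$ labels, and $r=2^{-i}d\geq2S^2$. After the last round, we have realized
\[
 \sum_c\sum_{y\in\{0,1\}^k}\ket{c,y}\bra c\otimes W_{c,y}\big(\bra y\otimes\1\big)U_c
\]
with known isometries $W_{c,y}:\C^{2^{-k}d}\to\C^{2^{-k}\kappa d}$. One final multiplexor, with label $(c,y)$, maps $W_{c,y}\varphi\mapsto\varphi\otimes\ket0$. The qubits holding $y$ and $\varphi$ together then contain $U_c\psi$. The total error is $O((k+1)2^{-\ell})$. As $k=O(1+\log\ell)$, this is at most $2^{-\ell/2}$ for $\ell\geq\ell_0$.

Round $i$ uses \Cref{cor:split} twice with size $\sigma_i:=2^{-i/2}\kappa\sigma/(2g)=O(2^{-i/2}\ell^3\sigma)$. Apart from its two subroutines, it therefore needs
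\[
 O\big(S^{3/2}(\ell+\log S)\,\sigma_i+2^{-i}\ell\kappa d\big)=O\big(2^{-i/2}\ell^{16}\sigma\big)
\]
$T$ gates, and the sum over $i$ is $O(\ell^{16}\sigma)$. Each of the two subroutines has size
\[
 \sigma_i\sqrt{2g/\mu}=\frac{2^{-i/2}\kappa\sigma}{\sqrt{2S}}=2^{-21-i/2}\sigma .
\]
Summed over all rounds, these sizes are at most $2^{-18}\sigma$. The final multiplexor has size $2^{-k/2}\kappa\sigma=2^{-18}\sigma$. This proves $(*)$.

We now show by induction on the integer $\sigma^2$ that, for every power of two $\ell\geq\ell_0$, the error $2^{-\ell/2}$ can be reached with $2C_1\sigma\ell^{16}$ $T$ gates. The subroutines in $(*)$ have smaller size, so the induction hypothesis applies to them with $2\ell$ in place of $\ell$. The total number of $T$ gates is then at most
\[
 C_1\sigma\ell^{16}+2C_1\,(2^{-17}\sigma)\,(2\ell)^{16}=2C_1\sigma\ell^{16}.
\]
The theorem follows by taking the least admissible $\ell$ with $2^{-\ell/2}\leq\varepsilon$.
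\end{proof}

A single unitary on $n$ qubits is a multiplexor of size $2^n$, so we arrive at the answer to our question:

\begin{corollary}\label{cor:main}
For all $n\geq1$ and $\varepsilon\in(0,1)$, we have $\cT(n,\varepsilon)=O\big(2^n\log^{16}(2/\varepsilon)\big)$. For every sufficiently small fixed $\varepsilon>0$,
\[
 \cT(n,\varepsilon)=\Theta(2^n).
\]
\end{corollary}
\begin{proof}
Apply \Cref{thm:main} with error $\varepsilon/4$. By property (c), the diamond-norm error is at most $\varepsilon/2$, which leaves room to remove the classical random numbers as described in \Cref{sec:prelim}. The lower bound is \Cref{eq:lower}.
\end{proof}

\section{Isometries, channels and limitations}\label{sec:iso}

In this section, we apply \Cref{thm:main} to operations that are not unitary, and then discuss its scope.\vspace*{5pt}

\paragraph{\bf Isometries and channels}
For an isometry from $\C^r$ to $\C^D$, one Householder reflection per column gives a $T$-count of order $r\sqrt D$, up to logarithmic factors \cite{LKS24,GKW24}. With adaptive circuits, the dependence on $r$ improves quadratically.

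\begin{corollary}\label{cor:iso}
For powers of two $r\leq D$ with $D\geq 2$, and $\varepsilon\in(0,1)$, every isometry $V:\C^r\to\C^D$ can be realized with error $\varepsilon$ using $O\big(\sqrt{rD}\,\log^{16}(2/\varepsilon)\big)$ $T$ gates. In particular, every channel on $n$ qubits with Kraus rank $R$ can be implemented to diamond-norm error $\varepsilon$ using $O\big(2^n\sqrt R\,\log^{16}(2/\varepsilon)\big)$ $T$ gates.
\end{corollary}
\begin{proof}
The case $D=r$ is \Cref{thm:main}. For $D>r$, we use the familiar binary-tree decomposition (cf.\ \cite{AO08}). Write $V=\sum_{y\in\{0,1\}}\ket y\otimes V_y$, and take polar decompositions $V_y=V_y'(V_y^*V_y)^{1/2}$ with isometries $V_y':\C^r\to\C^{D/2}$. The isometry $\sum_y\ket y\otimes(V_y^*V_y)^{1/2}$ can be applied by a unitary of dimension $2r$ on the input and one fresh qubit. Continue in the same way with the $V_y'$, controlled on $y$. In the last step, the remaining isometries already map into dimension $2r$ and are applied directly.

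This gives a product of $\log(D/r)$ multiplexors with blocks of dimension $2r$. The $i$-th one from the end has $2^{-i}D/r$ blocks and size $2^{1-i/2}\sqrt{rD}$. Realize it with error $2^{-i}\varepsilon$. The first claim follows from
\[
 \sum_{i\geq1}2^{-i/2}\big(i+\log(2/\varepsilon)\big)^{16}=O\big(\log^{16}(2/\varepsilon)\big).
\]
For the second, apply the first to a Stinespring isometry with $r=2^n$ and $D<2^{n+1}R$.
\end{proof}

\paragraph{\bf What remains open}
Our circuits depend on feed-forward in an essential way: the blocks $F_{c,\zeta}$ in \Cref{prop:sync} are computed only after $Z$ has been observed. Deferring the measurement would require a table of these blocks for all $Z$, and the saving would be lost. For circuits without measurements, we therefore do not improve the bound $\widetilde O(2^{8n/7})$ of \cite{LZJ26}, and Tan's conjecture remains open if it is read as a statement about such circuits. \Cref{cor:main} does show that any lower bound for them that grows faster than $2^n$ at constant error must make use of the absence of feed-forward.

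The dependence on the accuracy is not settled either, since \Cref{eq:lower,eq:upper} differ by a power of $\log(1/\varepsilon)$. Finally, the classical computation between measurements acts on exponentially large matrices, as any compiler for general unitaries must. It is free in the model, and we have not analyzed its cost.

\end{document}
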